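\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\vt}{\vartheta}
\newcommand{\Hy}{\mathrm{H}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{assumption}[prop]{Assumption}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\title{TASEP and last passage percolation with heavy tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study planar last passage percolation with i.i.d.\ weights, on the lattice (equivalently, TASEP with general waiting times) and on Poisson points. The weight law is a fixed small perturbation of the solvable one. We show that Kardar-Parisi-Zhang scaling ends at the fifth moment. If this moment is finite, the model converges to the directed landscape on the scale $n^{1/3}$. If the weights have tail $x^{-5}$, the limit is the same but the scale is $n^{1/3}(\log n)^{2/9}$. If the tail is $x^{-\alpha}$ with $\alpha$ slightly below $5$, the model leaves the universality class. On Poisson points its fluctuation and wandering exponents are then exactly
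$$
\chi=\frac{3}{2\alpha-1},\qquad \xi=\frac{\alpha+1}{2\alpha-1},
$$
as predicted by Zhang and Krug. On the lattice we obtain these values to first order in $5-\alpha$.

As an application, the Airy$_2$ barrier distributions of TASEP behind a moving wall persist for nearly exponential waiting times with five moments.
\end{abstract}

\sloppy

\section{Introduction}

In the totally asymmetric simple exclusion process (TASEP), particles on $\Z$ move to the right by unit steps, each step being made a random time after it becomes possible. For the step initial condition, the time of the $i$-th jump of the $k$-th particle is a \emph{last passage time}: the largest sum of waiting times along an up-right path from $(1,1)$ to $(i,k)$. The same maximization can be carried out over the points of a planar Poisson process carrying random weights.

With exponential weights on the lattice, or unit weights on Poisson points, these models are solvable. At distance $n$ the passage time has Tracy-Widom fluctuations of order $n^{1/3}$~\cite{BDJ99,Jo00}, and optimal paths wander on the scale $n^{2/3}$. The full scaling limit is the directed landscape~\cite{DOV22,DV21}, whose height functions form the KPZ fixed point~\cite{MQR21}. Solvability also gives access to constrained dynamics. Borodin-Bufetov-Ferrari~\cite{BBF21} showed that a deterministic wall in front of the first particle produces the distributions
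\begin{equation}\label{eqBarrier}
\Pb\Big(\sup_{x\in\R}\{\mathcal{A}_2(x)-g(x)\}\le S\Big)
\end{equation}
for a wide class of barriers $g$, where $\mathcal{A}_2$ is the Airy$_2$ process; see~\cite{FG24,Ge24} for extensions. These laws matter because they are believed not to depend on the distribution of the waiting times. In this paper we ask where that universality ends, and what replaces it.

The expected answer goes back to Zhang~\cite{Zh90} and Krug~\cite{Kr91}, see also Biroli-Bouchaud-Potters~\cite{BBP07}. Suppose that the weights have tail $x^{-\alpha}$, $\alpha>2$. The largest weight in a box of size $n^\xi\times n$ is of order $n^{(1+\xi)/\alpha}$, while a detour of size $n^\xi$ costs $n^{2\xi-1}$. Equating the two gives fluctuations of order $n^\chi$, where
\begin{equation}\label{eqFlory}
\chi=\frac{3}{2\alpha-1},\qquad \xi=\frac{\alpha+1}{2\alpha-1}.
\end{equation}
These values exceed $1/3$ and $2/3$ exactly when $\alpha<5$.

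Rigorous work has concerned other regimes. Hambly-Martin~\cite{HM07} treated $\alpha<2$, where the largest weights carry the whole passage time. Dey-Zygouras~\cite{DeZ16} and Berger-Torri~\cite{BT19} studied heavy-tailed polymers whose disorder strength vanishes as $n\to\infty$. Tracy-Widom limits for general weights were obtained in thin rectangles by Baik-Suidan~\cite{BS05} and Bodineau-Martin~\cite{BM05}, and Quastel-Sarkar~\cite{QS23} compared non-solvable exclusion processes with TASEP. Differentiability of the limit shape for general weights is a recent theorem~\cite{JRS26}. To our knowledge, \eqref{eqFlory} has not been proved for any fixed weight law with $2<\alpha<5$.

Our main result establishes this picture around the threshold $\alpha=5$, for weight laws that are close to the solvable ones and do not depend on $n$. There are three regimes.
\begin{itemize}
\item For every law in a neighborhood of the solvable one in the $L^5$ Wasserstein distance, the model converges to the directed landscape with the usual scaling.
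\item For $\alpha=5$ the limit is still the directed landscape, but the two scales are $n^{1/3}(\log n)^{2/9}$ and $n^{2/3}(\log n)^{1/9}$. We express the constants through the tail amplitude and the curvature.
\item For $\alpha$ slightly below $5$, no limit is Tracy-Widom. On Poisson points the variance is of exact order $n^{2\chi}$ and the wandering is of exact order $n^\xi$, with $\chi,\xi$ as in \eqref{eqFlory}. On the lattice the exponents agree with \eqref{eqFlory} up to $o(5-\alpha)$; in particular they are not $1/3$ and $2/3$.
\end{itemize}
Theorem~\ref{thmMain} gives the precise statement. We do not treat laws far from the solvable ones, nor the whole range $2<\alpha<5$. In the third regime we do not prove that the limit law is unique.

The proof has two ingredients. The first is a quantitative stability property of the landscape: a model that is $\e$-close to it over a range of scales is $\e^{1+c}$-close at the next scale, after four normalizing constants are adjusted. We replace the model by the landscape one time block at a time. This use of Lindeberg's method for max-plus products, together with the stationary horizon, is taken from Dauvergne-Zhang~\cite{DZ24}. To first order, a block acts as a local perturbation at the maximum of a Brownian path. We expand its effect in the spirit of corrected diffusion approximations~\cite{Si79} and find that only four terms survive the summation over blocks.

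The second ingredient is an exact first-order computation. We delete the weights larger than $h$ and then let $h$ grow. Each truncated model converges to the landscape, with a fluctuation amplitude $\sigma$ and a curvature $\kappa$ depending on $h$. To leading order $\kappa$ does not move, while
\begin{equation}\label{eqFlowIntro}
d\big(\sigma^{9/2}\big)=\frac{3}{40\sqrt\kappa}\;d\,\E[\omega^5;\omega\le h],
\end{equation}
where $\omega$ is a weight. As $\sigma$ grows, the next layer of large weights becomes relatively weaker. For $\alpha$ near $5$ this feedback keeps the model close to the landscape at all scales, as in the $\e$-expansion of Wilson-Fisher~\cite{WF72}, and it fixes the exponents.

Section~\ref{secProfiles} contains regularity estimates for the landscape. Section~\ref{secComparison} reduces the comparison with a nearby model to a first-order term, which is analyzed in Section~\ref{secFirstOrder}. Section~\ref{secCriterion} turns this into a finite-size criterion. The main theorem is stated and proved in Section~\ref{secLimit}, and Section~\ref{secWall} applies it to TASEP with a moving wall. The results we use from the literature are stated in Appendix~\ref{secKnown}.

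\section{Regularity of landscape profiles}\label{secProfiles}

\subsection{Conventions}
Let $\e>0$ be small and put
\begin{equation}
\Lambda=\log(1/\e),\qquad \ell=\Lambda^3,\qquad W=\Lambda^{20}.
\end{equation}
A quantity is \emph{negligible} if it is $O(\e^k)$ for every $k$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We omit negligible additive errors from all estimates. We write $a\lesssim b$ if $a\le C_\eta\e^{-\eta}b$ for every $\eta>0$. The constants $C,c>0$ may change from line to line.

Functions are upper semicontinuous with values in $[-\infty,\infty)$. A function is \emph{supported} in $J$ if it equals $-\infty$ off $J$, and $f_J$ is the restriction of $f$ to $J$ in this sense. A \emph{kernel} is a random function of two variables. Products are max-plus products:
$$
fA(y)=\sup_x\{f(x)+A(x,y)\},\qquad fAg=\sup_{x,y}\{f(x)+A(x,y)+g(y)\},
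$$
and similarly for $Ag$ and $AB$. We write
\begin{equation}
[fA_1\cdots A_kg]=\Pb(fA_1\cdots A_kg\le0),
\end{equation}
where the factors are independent. This notation is extended multilinearly to formal combinations of kernels, so that $[f(A-B)g]=[fAg]-[fBg]$.

Let $\cL$ be the directed landscape and $L^t(x,y)=\cL(x,0;y,t)$. For $\vt\in\R^4$ put
\begin{equation}
L_\vt^t(x,y)=(1+\vt_3)L^{(1+\vt_4)t}(x,y)+\vt_1t+\vt_2(y-x).
\end{equation}
Brownian motions have variance $2$ per unit length unless stated otherwise. We denote by $\m$ the $\sigma$-finite law of two-sided Brownian motion whose value at $0$ is distributed according to Lebesgue measure.

To work \emph{at scale $t$} means to measure distances in units of $t^{2/3}$ and heights in units of $t^{1/3}$. A function $g$ on an interval is \emph{$t$-regular} if, at scale $t$,
\begin{equation}\label{eqRegular}
|g(x)-g(y)|\le A+B|x-y|
\end{equation}
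with $(A,B)=(4\ell,2\ell)$. Still at scale $t$, divide the line into \emph{cells} of a common length between $1$ and $2$. A cell is \emph{active} for a function $S$ if $S$ reaches $-\ell^3$ on it. Let $N_t(S)$ be the number of active cells if $\sup S\le\ell^3$, and zero otherwise.

\subsection{Consequences of the Fredholm formula}

\begin{lem}\label{lemFredholm}
Let $w\ge1$, and let $f,g$ be supported in $[-w,w]$ with $\sup f=0$ and $g\le10w^2$.
\begin{itemize}
\item[(a)] Let $\varphi_i,\psi_i$, $1\le i\le4$, be $1$-Lipschitz and bounded by $1$. Then
$$
z\mapsto\Big[\Big(f+\sum z_i\varphi_i\Big)L^{1+z_4}\Big(g+\sum z_i\psi_i\Big)\Big]
$$
extends analytically to $\{z\in\mathbb{C}^4:|z|\le c\}$ and is bounded there by $\exp(Cw^{11})$.
\item[(b)] The law of $fL^1$ on $[-w,w]$, restricted to paths staying above $-10w^2$, is at most $\exp(Cw^{11})\m$.
\end{itemize}
\end{lem}
\begin{proof}
By monotone approximation we may take $f,g$ finitely supported and use the series \eqref{eqSeries}. Extend $\varphi_i,\psi_i$ to Lipschitz functions vanishing at $\pm2w$. By the Cameron-Martin formula for Brownian bridges, the hitting kernels of the perturbed functions are entire in $z$. By Cauchy-Schwarz and the reflection principle, for $|z|\le c$,
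$$
|H^f(u,v)|\le e^{Cw-c(u_+^2+v_+^2)/w},\qquad |H_g(u,v)|\le e^{Cw^3-c(u_-^2+v_-^2)/w}.
$$
Write $\zeta(u)=Cu_-^{3/2}-cu_+^{3/2}$, with constants that may change. The standard bounds on the Airy function give $|\mathsf{S}(-u)|\le\exp(Cw^3+\zeta(\operatorname{Re}u))$ for $|\operatorname{Im}u|\le1$ and complex $t$ with $|t-1|\le c$. Since $Cx^{3/2}-cx^2/w\le Cw^3$, integration gives
$$
|K(v,u)|\le\exp(Cw^3+\zeta(v)+\zeta(\operatorname{Re}u)),\qquad v\in\R,\ |\operatorname{Im}u|\le1.
$$
We claim that for real arguments
\begin{equation}\label{eqDet}
\big|\det[K(v_i,u_k)]_{i,k\le j}\big|\le j!\,e^{Cw^3j-cj^{11/8}}\prod_{i\le j}e^{\zeta(u_i)+\zeta(v_i)}.
\end{equation}
If half of the $|u_k|$ exceed $j^{1/4}$, this follows by adjusting the constants in $\zeta$. Otherwise $q\ge cj^{3/4}$ of the $u_k$ lie within $1/4$ of a single point. Expand those columns in Taylor series at that point, and bound the coefficients by Cauchy's estimate with radius $1$. Only terms with distinct orders survive. This gains a factor $2^{q-q(q-1)/2}$ and proves \eqref{eqDet}. The $j$-th term of \eqref{eqSeries} is therefore at most $e^{Cw^3j-cj^{11/8}}$, and (a) follows.

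For (b), let $\m'$ be $\m$ restricted to the paths on $[-2w,2w]$ that exceed $-10w^2$ somewhere in $[-w,w]$. Write each $H_g$ as the integral of $1-\one\{B+g\le0\}$ against $\m'$, and expand the product. The events $\{h+g\le0\}$ determine the law of $h\vee(-10w^2)$. Hence the law of $fL^1\vee(-10w^2)$ is the sum over $l\le j$ of the images of the signed measures
$$
\frac{(-1)^{j+l}}{j!}\binom jl\det[K(B_i(2w),B_k(-2w))]\prod_{i\le j}\m'(dB_i)
$$
under the map $(B_i)\mapsto(-10w^2)\vee B_1\vee\dots\vee B_l$.

Restrict to the case where this envelope stays above $-10w^2$. If two of $B_1,\dots,B_l$ meet on the envelope, exchange them after the first such point of $[-w,w]$. This preserves the product measure and the envelope and changes the sign of the determinant, so these configurations cancel. In the remaining ones the envelope is a single $B_i$. Integrate out the other paths and the two outer pieces of $B_i$, using \eqref{eqDet}. This gives (b).
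\end{proof}

In the rest of this section $\ell\le w\le\e^{-1/10}$. If $\sup f+\sup g>10w^2$, the probability in (a) is negligible for real $z$, so the restriction on heights can be ignored.

Let $F$ be an average, or a difference of two averages, of functions as in (a), and suppose that $|F|\le\eta$ at real points, with $\eta\ge\e^{10}$. Truncate the Taylor series of $F$ at degree $w^C$ and apply Markov's inequality for polynomials. On a smaller real ball we get
\begin{equation}\label{eqDerivatives}
|\nabla F|+|\nabla^2F|\le w^C\eta.
\end{equation}
The important point is that the bound is proportional to $\eta$. Taking $\eta=1$ and $\varphi_1=1$ gives
\begin{equation}\label{eqAnti}
\Pb(|fL^1g|\le x)\le w^Cx.
\end{equation}

We call $(f,g)$ \emph{point data} if $f$ is supported at $0$ and $g$ at one of the points $0,\pm1$.

\begin{lem}\label{lemParameters}
Let $f,g$ be supported in $[-w,w]$.
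\begin{itemize}
\item[(a)] $|[f(L^1_\vt-L^1)g]|\le w^C|\vt|$.
\item[(b)] If $f,g$ are $\frac13$-H\"older on $[-w,w]$ with constant $w$, then $[f(L^1_\vt-L^1)g]$ is linear in $\vt$ up to an error $w^C|\vt|^{1+c}$.
\item[(c)] The supremum of $|[f(L^1_\vt-L^1)g]|$ over point data is at least $c\min(|\vt|,1)$.
\end{itemize}
\end{lem}
\begin{proof}
W.o.p.\ $L^1_\vt$ is within $w^C|\vt|$ of $L^{1+\vt_4}$ on $[-w,w]^2$. So (a) follows from \eqref{eqDerivatives} and \eqref{eqAnti}.

In (b) we may assume $|f|,|g|\le w^C$. Choose $\bar f,\bar g$ within $\eta$ of $f,g$, with Lipschitz constants $w^C\eta^{-2}$. Divide the inequality $fL^1_\vt g\le0$ by $1+\vt_3$. By \eqref{eqAnti}, its probability is
$$
\big[(f+\vt_1-\vt_2x-\vt_3\bar f)L^{1+\vt_4}(g+\vt_2y-\vt_3\bar g)\big]+O\big(w^C(|\vt|\eta+|\vt|^2)\big).
$$
By \eqref{eqDerivatives}, the first term is affine in $\vt$ up to $(w/\eta)^C|\vt|^2$. Take $\eta=|\vt|^c$.

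For (c), note that $L^1_\vt(0,y)$ is a Tracy-Widom variable with scale $(1+\vt_3)(1+\vt_4)^{1/3}$ and shift $\vt_1+\vt_2y-y^2(1+\vt_3)/(1+\vt_4)$.
\end{proof}

\subsection{Local comparison with Brownian motion}
Sarkar-Vir\'ag~\cite{SV21} proved that $fL^1$ is locally absolutely continuous with respect to Brownian motion. We need a quantitative version on short intervals.

\begin{lem}\label{lemDensity}
Let $f$ be supported in $[-w,w]$. There are $\rho$ and $D$ with $1/\rho\lesssim w^2$ and $D\lesssim w$ such that, on every interval of length $\rho$ in $[-w,w]$, the law of $fL^1$ is at most $D\m$ plus a measure of negligible mass.
\end{lem}
\begin{proof}
Let $z$ be the center of the interval. Put $w_0=(\log\Lambda)^3$, $k=\lceil\Lambda/(\log\Lambda)^2\rceil$ and $t_j=w^{-3}\ell^{-18j}$. At each time $1-t_j$, $0\le j\le k$, restrict the profile to distance $\ell^2t_j^{2/3}$ from $z$. By Lemma~\ref{lemKnownShape} the unrestricted profile at that time is w.o.p.\ $t_j$-regular. So w.o.p.\ the restrictions do not change the final profile within distance $\rho=t_k^{2/3}$ of $z$.

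Consider the transition from time $1-t_j$ to time $1-t_{j+1}$, from any restricted profile. Work at scale $t'=\ell^{-9}t_j$, and let $h$ be the profile one unit of time before the end. By Lemma~\ref{lemKnownSH}, its increments in the window lie between those of two Brownian motions with drifts of size at most $1$. Hence, outside an event of probability $Ce^{-cw_0}$:
\begin{itemize}
\item $|h(x)-h(z)|\le w_0+2|x-z|$ in the window;
\item the final profile on $[z-1,z+1]$ is the one produced by $h_{[z-w_0,z+w_0]}$;
\item the latter satisfies the lower bound in Lemma~\ref{lemFredholm}(b) with $w=w_0$.
\end{itemize}
Thus each transition law is the sum of a part bounded by $\exp(Cw_0^{11})t_k^{-1/3}\m$, in the original units, and a part of mass at most $Ce^{-cw_0}$.

Using the second part $k$ times in a row has negligible probability. Once the first part has been used, the later transitions preserve the bound, because $\m$ is invariant (Lemma~\ref{lemKnownReversal}) and the restrictions are w.o.p.\ irrelevant for Brownian data as well. Finally $\exp(Cw_0^{11})\ell^{18k}\lesssim1$.
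\end{proof}

\begin{lem}\label{lemCount}
Let $f,g$ be supported in $[-w,w]$ and $\e\le t\le1$. Then $N_t(fL^1+g)\lesssim w^C$ w.o.p., and
$$
\E N_t(fL^1+g)\lesssim w^Ct^{1/3}.
$$
For a Brownian motion $B$, $N_t(B+g)\lesssim1$ w.o.p. The same holds if $\ell^3$ is replaced by $2\ell^3$ in the definition of $N_t$.
\end{lem}
\begin{proof}
Work at scale $t$ and put $H=4\ell^3$, $R=H^2\Lambda^4$. Call a cell \emph{high} if $B+g$ comes within $H$ of its supremum there. Fix $k$, and consider $k$ cells at mutual distance at least $10R$. Let $E$ be the set of paths $B$ for which all of them are high. Let $\varphi$ equal $3H$ on these cells and decrease linearly to $0$ over distance $R$. Its Cameron-Martin energy is $O(k\Lambda^{-4})$, so
$$
\Pb(B\in E)\le2\Pb(B-\varphi\in E)+e^{-\Lambda^2}.
$$
If $B-\varphi\in E$, then the $k$ cells are high for $B$, and every high cell meets the support of $\varphi$. For a given $B$ this happens for at most $(CkR)^k$ tuples. So the expected number of separated $k$-tuples of high cells is at most $3(CkR)^k$. As $k$ is arbitrary, w.o.p.\ the number of high cells is $\lesssim1$.

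Lemma~\ref{lemDensity} transfers this to $fL^1$ on each of $O(w/\rho)$ intervals. Since $N_t(S)>0$ forces $|\sup S|\le2\ell^3t^{1/3}$, the bound on the mean follows from \eqref{eqAnti}.
\end{proof}

\subsection{Smoothing}

\begin{lem}\label{lemSmoothing}
Let $J=[-w,w]$, and let $L_1,L_2$ be independent copies of $L^1$ with both variables restricted to $J$. For two random functions $g',g''$ on $J$, put
$$
\Phi(k)=\Pb(\sup(k+g')\le0)-\Pb(\sup(k+g'')\le0),
$$
and assume that $|\Phi(k)|\le\eta$ for all $k$, where $\eta\ge\e^{10}$. If $h,h'$ are real functions on $J$ with $|h-h'|\le\delta$, where $\e\le\delta\le1$, then
$$
|\E\Phi(hL_1L_2)-\E\Phi(h'L_1L_2)|\le w^C\eta\,\delta^{1/4}.
$$
\end{lem}
\begin{proof}
Divide $J$ into intervals of length $r\asymp\delta^{1/2}$, and let $\varphi$ be the linear interpolation of $h'L_1-hL_1$ on this grid. Then $|\varphi|\le\delta$ and $|\varphi'|\le C\delta^{1/2}$. Given $L_1$, the bound \eqref{eqDerivatives} shows that replacing $hL_1$ by $hL_1+\varphi$ changes $\E\Phi(\,\cdot\,L_2)$ by at most $w^C\eta\delta^{1/2}$. It remains to prove that
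\begin{equation}\label{eqSameOutput}
\Pb\big((hL_1+\varphi)L_2\ne h'L_1L_2\big)\le w^Cr^{1/2}.
\end{equation}

Take $F_\pm$ from Lemma~\ref{lemKnownSH} for $L_1$, and $F'_\pm$ for the first variable of $L_2$. On a grid interval where $F_+-F_-$ is constant, the increments of $L_1(x,\cdot)$ do not depend on $x$, so that $hL_1+\varphi=h'L_1$ there. Hence the event in \eqref{eqSameOutput} requires a grid interval $[z,z+r]$ on which $F_+-F_-$ is not constant, and on which some function $L_1(x,\cdot)+L_2(\cdot,x')$ comes within $2\delta$ of its maximum over $J$. W.o.p.\ this implies three independent events:
\begin{itemize}
\item $Q_z\le w^C\sqrt r$;
\item to the left of $z$ in $J$, $F_++F'_+$ exceeds its value at $z$ by at most $w^C\sqrt r$;
\item to the right of $z$ in $J$, $F_-+F'_-$ exceeds its value at $z$ by at most $w^C\sqrt r$.
\end{itemize}
If $e_\pm$ are the distances from $z$ to the ends of $J$, their joint probability is at most $w^Cr^{1/2}\prod_\pm\min(1,(r/e_\pm)^{1/2})$. Summing over $z$ gives \eqref{eqSameOutput}.
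\end{proof}

\section{Comparison between a nearby model and the landscape}\label{secComparison}

\subsection{Assumptions}
A kernel $A$ of duration $t$ is \emph{tame} if w.o.p., at scale $t$,
\begin{equation}\label{eqTame}
\begin{aligned}
A(x,y)&\le\ell-2u(y-x)+u^2&&\text{for all }x,y\text{ and }|u|\le100W,\\
A(x,y)&\ge-\ell-(y-x)^2&&\text{for }|y-x|\le100W.
\end{aligned}
\end{equation}
Here $\ell$ is replaced by $\log^3|x|$ when $|x|>1/\e$.

The kernel is \emph{local} if the following holds at scale $t$. For any sets $U_1,U_2\subset[-1/\e,1/\e]$ at distance at least $\ell^3/10$, functions bounded by $1$ of the two families $\{A(x,y):x\in U_i,\ |y-x|\le\ell^{5/4}\}$ have negligible covariance. The landscape is tame and local, see Lemmas~\ref{lemKnownShape} and~\ref{lemKnownBase}.

Let $d$ be a power of $2$ with $\e^{c_*}\le d\le\e^{c_0/2}$. Here $c_*$ is a small absolute constant and $c_0\in(0,c_*/2)$ is arbitrary. All exponents in Sections~\ref{secComparison} and~\ref{secFirstOrder} are independent of $c_0$. Only the required smallness of $\e$ depends on it.

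\begin{assumption}\label{assModel}
We are given kernels $M^I$ for the dyadic intervals $I\subset[0,1]$ with $|I|\ge d$, such that:
\begin{itemize}
\item[(a)] Each kernel is the product of the kernels of the two halves, and kernels of disjoint intervals are independent. Kernels of equal duration have the same law up to a spatial translation. Their laws are periodic in space, with a period at most $2d^{2/3}$.
\item[(b)] For $|I|\le1/2$, the kernel $M^I$ is tame and local.
\item[(c)] For $|I|\le1/2$, we have $|[f(M^I-L^{|I|})g]|\le\e$ whenever $f,g$ are supported in a common interval of length $\Lambda^{16}|I|^{2/3}$.
\end{itemize}
\end{assumption}

For unions of dyadic intervals, $M^{[s,s']}$ denotes the product. The family $L_\vt$ with $|\vt|\le C\e$ satisfies the assumption with $\Lambda^C\e$ in (c), by Lemma~\ref{lemParameters}(a). This factor affects none of the estimates below.

Put $I_0=[-10W,10W]$. Every product of $M$'s and $L$'s that we consider can be grouped into tame kernels whose durations $t_i$ satisfy $\sum t_i^{1/3}\le C$. Apply \eqref{eqTame} with $u=\pm16W$ before and after a junction. It follows that, in a product of total duration $1$, optimal paths between points of $[-2W,2W]$ w.o.p.\ pass the junctions inside $I_0$. We restrict intermediate profiles to $I_0$ without further comment.

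\begin{lem}\label{lemRegular}
Let $M$ be a tame kernel of duration $t$. Let $g$ satisfy \eqref{eqRegular} on an interval, with $A\le4\ell$ and $B\le90W$. Then w.o.p.\ the following holds at scale $t$, for $x$ in that interval.
\begin{itemize}
\item[(a)] The maximizers for $Mg(x)$ lie within $B/2+3\sqrt\ell$ of $x$, and $|Mg-g|\le B^2/4+5\ell$.
\item[(b)] $Mg$ satisfies \eqref{eqRegular} with constants $(2\ell,B+4\sqrt\ell)$.
\end{itemize}
\end{lem}
\begin{proof}
By \eqref{eqTame}, $Mg$ is within $\ell$ of $\bar g(x)=\sup_y\{g(y)-(y-x)^2\}$. Compare a maximizer at distance $z>B/2$ from $x$ with the point at distance $B/2$ on the same side. This gives $(z-B/2)^2\le A$ for $\bar g$, and $(z-B/2)^2\le A+2\ell$ for $Mg$. In particular $\bar g$ is $(B+2\sqrt A)$-Lipschitz, and both claims follow.
\end{proof}

Passing from scale $t$ to scale $t/2$ multiplies $(A,B)$ by $(2^{1/3},2^{-1/3})$. Suppose that we apply tame kernels of nonincreasing dyadic durations, using each duration between the first and the last once or twice. By iterating (b), the result is w.o.p.\ regular at the last scale in each of two cases:
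\begin{itemize}
\item[(R1)] The initial function satisfies \eqref{eqRegular} with $A=B=\ell$ at the first scale. This covers Brownian motions, and landscape profiles at small enough scales.
\item[(R2)] The initial function is arbitrary on $I_0$, the first duration is $1/2$, and the last is at most $W^{-4}$. Indeed, after the first kernel \eqref{eqRegular} holds with $(2\ell,64W)$.
\end{itemize}
The same statements hold for products $fM$.

\subsection{Replacing a single block}
We first extend Assumption~\ref{assModel}(c) to long intervals.

\begin{lem}\label{lemDependent}
Let $(A_i)_{i\le k}$ and $(A_i')_{i\le k}$ be events, $k\le1/\e$. Assume that in each sequence the events before any index and those after it are independent up to a negligible error. Assume also that
$$
\Big|\Pb\Big(\bigcap_{i\in I}A_i\Big)-\Pb\Big(\bigcap_{i\in I}A_i'\Big)\Big|\lesssim\e
$$
for all sets $I$ of diameter at most $\Lambda^6$. Then the difference for $I=\{1,\dots,k\}$ is $\lesssim k\e$.
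\end{lem}
\begin{proof}
Let $p_i=\Pb(A_i^c)$. We may assume that the sums $\sum p_i$ for the two sequences differ by at most $1$, as otherwise the claim is trivial. If $\sum p_i\ge\Lambda^2$, then both probabilities are negligible, as one sees by keeping every second index. So let $\sum p_i\le\Lambda^2$.

Put $j=\lceil\Lambda/\sqrt{\log\Lambda}\rceil$. In each successive group of $\lceil\Lambda^5\rceil$ indices, choose the stretch of $j$ consecutive indices with the smallest sum of $p_i$. The sum of $p_i$ over all stretches is at most $2j\Lambda^{-3}$. On a stretch, with $a_i$ the indicators of the events and $b_i=1-a_i$, we have
$$
a_1\cdots a_j=\sum_{l=1}^j(-1)^{l-1}b_1\cdots b_{l-1}\,a_{l+1}\cdots a_j+(-1)^jb_1\cdots b_j.
$$
The last term is nonzero with probability at most $(C\Lambda^{-2})^{j/2}$, which is negligible, so we drop it. The $l$-th term of the sum does not involve the index $l$, and the expectation factorizes there.

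Doing this one stretch at a time expresses $\Pb(\bigcap A_i)$ through a product of $j\times j$ matrices, indexed by the omitted indices in consecutive stretches. Each entry is a signed sum of at most $2^j$ probabilities covered by the assumption, and $2^j\lesssim1$. So the entries for the two sequences differ by $\lesssim\e$. The absolute row sums are at most $1+jp_i$, where $i$ is the first index of the next stretch, and the product of these bounds is at most $e$. Replacing the matrices one at a time gives the claim.
\end{proof}

\begin{prop}\label{propBlock}
Let $I$ be dyadic of length $t\in[d,1/2]$. Let $g$ be $t$-regular on a subinterval of $[-\e^{-1/2},\e^{-1/2}]$, and let $f$ be arbitrary on that interval. Then
$$
|[f(M^I-L^t)g]|\lesssim\e\,N_t(f+g).
$$
The same holds with the roles of $f$ and $g$ exchanged.
\end{prop}
\begin{proof}
Work at scale $t$. By Lemma~\ref{lemRegular}(a), only displacements up to $2\ell$ matter, and both kernels change $g$ by at most $2\ell^2$. So inactive cells can be discarded, and both probabilities are negligible if $\sup(f+g)>\ell^3$.

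Divide the line into intervals of length $\ell^3$ and list those that meet an active cell. Let $A_i$ be the event that $f(x)+M^I(x,y)+g(y)\le0$ for all $x$ in the $i$-th listed interval and $|y-x|\le2\ell$. Define $A_i'$ in the same way with $L^t$. Locality gives the independence required in Lemma~\ref{lemDependent}. A set of indices of diameter $\Lambda^6$ splits at the spatial gaps into at most $\Lambda^6+1$ almost independent runs, and Assumption~\ref{assModel}(c) applies to each run. The lemma gives the result.
\end{proof}

\subsection{First-order expansion}
Choose powers of $2$
\begin{equation}\label{eqScales}
m\asymp d^{c_1},\qquad t\asymp m^{1/10},\qquad\tau\asymp t^{c_2},
\end{equation}
where $c_1,c_2$ are small absolute constants. Thus $d\ll m\ll t\ll\tau\ll1$.

\begin{lem}\label{lemCoupling}
Let $f$ be supported in $[-2W,2W]$ and let $s<1$ be a multiple of $d$. Put $\delta=d^{1/400}$. Then $fM^{[0,s]}L^{m/3}$ and $fL^{s+m/3}$ can be coupled so that, with probability at least $1-\delta$, they differ by at most $\delta$ on $I_0$.
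\end{lem}
\begin{proof}
Take $p\asymp d^{-1/100}$ equally spaced points $y_j\in I_0$. Let $\Psi$ be a function of the values at these points, with all derivatives of order at most $4$ bounded by $1$. Replace the blocks of length $d$ one at a time, starting from time $s$.

In each step we compare $\E\Psi((hAg_j)_{j\le p})$ for $A=M^I$ and $A=L^d$. Here $h$ is the profile before the block, and $g_j=L^{s'}(\cdot,y_j)$ for some $s'\ge m/3$. By \eqref{eqTame} only $|x|\le m^{-2}$ matters, and in that region the $g_j$ are w.o.p.\ $d$-regular. Condition on $h$ and the $g_j$. The variables $X_j=hAg_j-\sup(h+g_j)$ are w.o.p.\ bounded by $2\ell^2d^{1/3}$.

The joint distribution function of any three of the $X_j$ has the form $[hAg]$, where $g$ is a maximum of vertical shifts of the $g_j$. Such a $g$ is again regular. By Proposition~\ref{propBlock} and integration by parts, the truncated joint moments of order at most $3$ differ by at most $\e d^{-C}$ for the two choices of $A$. Taylor's formula bounds the total error by
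$$
Cd^{-1}p^4(\e d^{-C}+\ell^8d^{4/3})\le p^4d^{1/4}.
$$
Mollifying Lipschitz functions on the scale $d^{1/100}$, we see that the two vectors are within $Cd^{1/100}$ in the bounded Lipschitz distance for the maximum norm. Strassen's theorem couples them with error $Cd^{1/200}$. Both profiles are w.o.p.\ $\frac13$-H\"older with constant $m^{-C}$ by Lemma~\ref{lemKnownShape}, which extends the bound to $I_0$ when $c_1$ is small.
\end{proof}

\begin{prop}\label{propExpansion}
For $f,g$ supported in $[-2W,2W]$,
\begin{equation}\label{eqExpansion}
[f(M^{[0,1]}-L^1)g]=\sum_I[fL^s(M^I-L^t)L^{1-s-t}g]+O(\e\tau^{1/4}),
\end{equation}
where $I=[s,s+t]$ runs over the dyadic intervals of length $t$ in $[\tau,1-\tau]$.
\end{prop}
\begin{proof}
Replacing blocks from the right, we write the left side as
\begin{multline*}
[fM^{[0,1-\tau]}(M^{[1-\tau,1]}-L^\tau)g]+\sum_I[fM^{[0,s]}(M^I-L^t)L^{1-s-t}g]\\
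+[f(M^{[0,\tau]}-L^\tau)L^{1-\tau}g].
\end{multline*}

\textbf{The boundary terms.} The last term is $\lesssim\e\tau^{1/3}$ by Proposition~\ref{propBlock} and Lemma~\ref{lemCount}. In the first term, $h=fM^{[0,1-\tau]}$ is w.o.p.\ both $\tau$-regular and $m$-regular by (R2). So this term is $\lesssim\e\,\E N_\tau(h+g)$, and $h$ is within $\ell^3m^{1/3}$ of $hL^{m/3}$. Lemmas~\ref{lemCoupling} and~\ref{lemCount} then give $\E N_\tau(h+g)\lesssim\tau^{1/3}+\delta/\tau\lesssim\tau^{1/3}$.

\textbf{The sum.} We must replace $M^{[0,s]}$ by $L^s$. Put $k=L^{1-s-t}g$, $M'=M^{[s,s+m]}$ and $M''=M^{[s+m,s+t]}$. Then
\begin{equation}\label{eqSplit}
M^I-L^t=(M'-L^m)M''+L^m(M''-L^{t-m}).
\end{equation}
Replace the blocks of length $m$ in $M''$ from the right. By Proposition~\ref{propBlock}, the functional $\Phi(h)=[h(M''-L^{t-m})k]$ satisfies
\begin{equation}\label{eqCrude}
|\Phi(h)|\le\e m^{-C}\qquad\text{for every }h\text{ on }I_0.
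\end{equation}

By (R1), $M''k$ is w.o.p.\ $m$-regular. So, for any $h$, the first term of \eqref{eqSplit} contributes $\lesssim\e\,\E N_m(h+M''k)$. The probability that a given cell is counted in $N_m$ is a difference of two probabilities of the form $[h'M''k]$. Therefore \eqref{eqCrude} and Lemma~\ref{lemCount} give
$$
\E N_m(h+M''k)\le\E N_m(h+L^{t-m}k)+\e m^{-C}\lesssim\tau^{-C}m^{1/3}.
$$

In the second term of \eqref{eqSplit}, write $L^m$ as a product of three copies of $L^{m/3}$. Use the first copy in Lemma~\ref{lemCoupling}. Use the other two in Lemma~\ref{lemSmoothing}, at scale $m/3$ and with the bound \eqref{eqCrude}. Replacing $M^{[0,s]}$ by $L^s$ then costs at most $\e m^{-C}\delta^{1/4}$.

There are fewer than $1/t$ blocks, so the total cost is $\lesssim\e t^{-1}(\tau^{-C}m^{1/3}+m^{-C}\delta^{1/4})$. This is at most $\e\tau$ when $c_1,c_2$ are small.
\end{proof}

\section{The first-order term}\label{secFirstOrder}
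We keep Assumption~\ref{assModel} and the scales \eqref{eqScales}. Put $M_0=M$ and $M_i=L_{\e e_i}$ for $1\le i\le4$, where $e_i$ are the coordinate vectors. For $\mathbf{c}\in\R^5$ let
$$
T=\sum_{i=0}^4\mathbf{c}_i(M_i^I-L^t).
$$

\begin{prop}\label{propLinear}
There is a unit vector $\mathbf{c}$ such that, for all $f,g$ and $I$ as in Proposition~\ref{propExpansion},
$$
|[fL^sTL^{1-s-t}g]|\le\tau^{-C}\e\,t^{4/3}.
$$
\end{prop}

Proposition~\ref{propBlock} alone would give $t^{1/3}$ in place of $t^{4/3}$. The proof occupies Sections~\ref{secBrownian}--\ref{secSummation}. The errors $\e^2t^{-C}$ that arise on the way are smaller than the claimed bound.

\subsection{Reduction to Brownian data}\label{secBrownian}
Suppose that, at some scale, $g$ is regular and $\sup(f+g)\le\ell^3$. A \emph{cluster} is a maximal collection of active cells with gaps shorter than $\ell^3$. For a tame local kernel $A$ of that duration, Lemma~\ref{lemRegular} and locality give $[fAg]=\prod_\cC[f_\cC Ag]$, the product being over clusters. For two such kernels we get
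\begin{equation}\label{eqCluster}
[f(A'-A)g]=\sum_\cC[f_\cC(A'-A)g]\,[f_{\cC^c}Ag]+O\Big(\Big(\sum_\cC|[f_\cC(A'-A)g]|\Big)^2\Big).
\end{equation}

Let $\Omega=\tau^{-C_1}$, with $C_1$ a large absolute constant. Condition on the forward profile at time $s-1/\Omega$ and on the backward profile at time $s+t+1/\Omega$. Rename them $f,g$, and pass to scale $1/\Omega$. The duration of $T$ becomes $\Omega t$, which we again call $t$. We write $a\preceq b$ for $a\le\Omega^Cb$.

Formula \eqref{eqCluster} applies to $A'=L^1M_i^IL^1$ and $A=L^{2+t}$, because each factor is local and the relevant displacements are $O(\ell)$. Its error term is at most $\e^2t^{-C}$ by Proposition~\ref{propBlock}. By Lemma~\ref{lemCount}, w.o.p.\ the clusters have length at most $\tau^{-C}$, with $C$ independent of $C_1$. For $C_1$ large they are much shorter than the intervals of Lemma~\ref{lemDensity}.

Enlarge each cluster by about $\ell^3/2$ on both sides to an interval $J$ with integer ends, and let $J^+$ be its $\ell^3$-neighborhood. There are $\preceq1$ possible intervals $J$. On $J^+$ we bound the laws of $f$ and $g$ by Lemma~\ref{lemDensity}. Let $\m_2$ be $\m\otimes\m$ modulo the shifts $(f,g)\mapsto(f+x,g-x)$. It is enough to show, for $|J|\le\Omega$, that
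\begin{equation}\label{eqBrownianGoal}
\Big|\int\Psi(f,g)\,[f_JL^1TL^1g]\,d\m_2\Big|\preceq\e t^{4/3}.
\end{equation}
Here $\Psi$ is any function of $(f,g)$ on $J^+$ with $|\Psi|\le1$ that vanishes unless three conditions hold: $f,g$ are $1$-regular on $J^+$; $|f+g|\le\Omega^2$ on $J^+$; and $f+g\le-\ell^3$ within distance $\ell^3/4$ of the ends of $J$.

\subsection{Time reversal}
Put $f_1=fL^1$, $f_2=f_1L^t$, $g_1=L^1g$, and
$$
S=f_2+g_1,\qquad D=f_2-g_1,\qquad X=(S,D).
$$
As $f+g$ is very negative near the ends of $J$, we may impose the restriction to $J$ on $f_1$ instead of $f$. Now apply \eqref{eqCluster} at scale $t$ to $f_1,g_1$. Choose the cell length $a$ to be a multiple of the period of $M^I$, and translate the cells with the block. The choice of $\mathbf{c}$ below will then not depend on $I$.

Put $r=\Omega t^{2/3}$ and $\delta=\Omega\sqrt r$. By Lemma~\ref{lemCount}, w.o.p.\ all clusters are shorter than $r/4$. Let $\cC^+$ be the convex hull of $\cC$, enlarged by $\ell^3t^{2/3}/2$. The second factor in \eqref{eqCluster} is the conditional probability, given $f_1,g_1$, that $S\le0$ on $J\setminus\cC^+$.

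By Lemma~\ref{lemKnownReversal} we may sample $(f_2,g_1)$ from $\m_2$ and recover the other profiles using independent landscape kernels $L_1,L_2,L_3$ of durations $t,1,1$:
$$
f_1=f_2\ominus L_1,\qquad f=f_1\ominus L_2,\qquad g=g_1\ominus L_3.
$$
From now on, integrals include the expectation over these kernels. Let $J'$ be $J$ with two units removed at each end. The integral in \eqref{eqBrownianGoal} becomes
\begin{equation}\label{eqLocalSum}
\sum_{z\in J'}\int\Psi\,V_z\,\one\{S\le0\text{ on }J\setminus[z-r,z+r]\}\,d\m_2,
\end{equation}
where $z$ runs over the cell ends and
$$
V_z=[(f_1)_\cC Tg_1]\,\one\{S\le0\text{ on }[z-r,z+r]\setminus\cC^+\}.
$$
Here $\cC$ is the cluster with left end $z$. We set $V_z=0$ unless such a cluster exists and is shorter than $r/4$, the functions $f_1,g_1$ are $t$-regular with sum at most $\ell^3t^{1/3}$ on $[z-r/2,z+r/2]$, and $X$ stays within $\delta$ of $(0,D(z))$ on $[z-r,z+r]$.

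In this definition we compute $f_1$ from the restriction of $f_2$ to $[z-r,z+r]$ and the entries of $L_1$ with displacement at most $\ell^{5/4}t^{2/3}$, which w.o.p.\ changes nothing. Thus $V_z$ is a local function of $X$ and $L_1$. It is linear in $\mathbf{c}$, and $|V_z|\preceq\e$ by Proposition~\ref{propBlock}.

The function $V_z$ lives near a maximum of $f_2+g_1$, whereas the reversed evolution reads $f_2$ and $g_1$ near their minima. The next lemma makes this precise. For an interval $Q\subset J$, let $\Psi^Q$ be the value of $\Psi$ when $f_2$ and $g_1$ are set to $+\infty$ inside $Q$. Let $P_Q$ be the event that $S\le0$ on $J\setminus Q$ and $|S|\le\Omega^2|Q|^{1/2}$ at the ends of $Q$.

\begin{lem}\label{lemCone}
If $r\le|Q|\le3$ and $Q$ is at distance at least $1$ from the ends of $J$, then
$$
\int\one_{P_Q}|\Psi-\Psi^Q|\,d\m_2\preceq|Q|^{7/2}.
$$
\end{lem}
\begin{proof}
If $\Psi\ne\Psi^Q$, then one of the infima defining $f$ or $g$ on $J^+$ is attained in $Q$. The two cases are alike. So suppose that $y_0\in Q$ minimizes $f_2-(L_2L_1)(x,\cdot)$ for some $x\in J^+$. Take $F_\pm$ from Lemma~\ref{lemKnownSH} for $L_2L_1$. Then
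$$
f_2(y)-f_2(y_0)\ge F_-(y)-F_-(y_0)\qquad\text{for }y>y_0,
$$
and the same holds with $F_+$ for $y<y_0$.

On $P_Q$, the increments of $F_-$, $f_2$ and $-g_1$ from the right end of $Q$ therefore stay in this order, up to an error $\preceq|Q|^{1/2}$. These are three independent Brownian motions. We use the constraint over a length $\Omega^{-C}$, short enough for the drift of $F_-$ to be harmless. By the Karlin-McGregor formula, three Brownian motions with initial gaps $x$ avoid each other for time $u$ with probability at most $C(x/\sqrt u)^3$. So the constraint has probability $\preceq|Q|^{3/2}$.

The left side gives the same factor, with $F_+$ in place of $F_-$. The two sides are independent by Lemma~\ref{lemKnownSH}. Integration over the height of $S$ gives the remaining factor $|Q|^{1/2}$.
\end{proof}

For $Q=[z-2r,z+2r]$, the function $\Psi^Q$ depends w.o.p.\ only on entries of $L_1$ that are far from those used in $V_z$. In the $z$-th term of \eqref{eqLocalSum}, replace $\Psi$ by $\Psi^Q$. By locality we may then replace $V_z$ by its expectation $\bar V_z$ over $L_1$. Finally change $\Psi^Q$ back to $\Psi$. By Lemma~\ref{lemCone} the total error is $\preceq t^{-2/3}\e r^{7/2}\preceq\e t^{5/3}$. The function $\bar V_z$ depends only on $X$ in $[z-r,z+r]$.

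\subsection{Choice of the coefficients}
For $\gamma\in\R$ define
\begin{multline}\label{eqFz}
F_z=\bar V_z\one\{S\le0\text{ on }J\setminus[z-r,z+r]\}\\
+\gamma\,\one\{S\le0\text{ on }J\}\big(\one\{S(z+a)\ge-\delta\}-\one\{S(z)\ge-\delta\}\big).
\end{multline}
The second term telescopes in $z$, and its boundary terms are negligible when integrated against $\Psi$. So it suffices to bound $\int\Psi\sum_zF_z\,d\m_2$.

For a dyadic interval $Q\subset J'$ of length $R\le1$, let $3Q$ be the concentric interval of length $3R$. Let $\E_Q$ be the conditional expectation given $X$ outside $3Q$. Let $R_0$ be a power of $2$ with $R_0\asymp\Omega^2\delta^2$.

\begin{lem}\label{lemMoments}
There are a unit vector $\mathbf{c}$ and a number $\gamma$ with $|\gamma|\preceq\e$, independent of $\Psi$ and $J$, such that for $z\in Q$ and $R\ge R_0$,
$$
|\E_QF_z|\preceq\e t^2R^{-3},
$$
provided that $|S|$ at the ends of $3Q$, and the increment of $D$ across $3Q$, are at most $\Omega\sqrt R$ in size.
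\end{lem}
\begin{proof}
Write $(p,q)$ for the values of $(S,D)$. Let $u(x,p,q)$ be the heat kernel of $X$, killed at $p=0$, from the left end of $3Q$ to $(x,p,q)$. Let $v(x,p,q)$ be the killed kernel from $(x,p,q)$ to the right end. Both are odd in $p$, and they satisfy $u_x=2\Delta u$ and $v_x=-2\Delta v$.

Apart from the constraint outside $3Q$, $\E_QF_z$ is a ratio whose denominator is the free heat kernel across $3Q$. The first term of \eqref{eqFz} contributes to the numerator
$$
\int u(z-r,p,q)\,k(p,p',q'-q)\,v(z+r,p',q')\,dp\,dp'\,dq\,dq'.
$$
The function $k$ depends only on $\bar V$. It is supported where its three arguments are $O(\delta)$, and $\int|k|\preceq\e\delta$.

Expand $u$ and $v$ at $(z,0,q)$, counting $p,p',q'-q$ with degree one and $r$ with degree two. Remove the $x$-derivatives by the heat equations, and integrate by parts in $q$. By oddness, the terms of degree at most four add up to
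\begin{equation}\label{eqFive}
\int\big(k_1u_pv_p+k_2u_pv_{pq}+k_3u_pv_{pqq}+k_4u_{ppp}v_p+k_5u_pv_{ppp}\big)(z,0,q)\,dq.
\end{equation}
The numbers $k_1,\dots,k_5$ are moments of $k$. They are linear in $\mathbf{c}$, they do not depend on $z$ or $Q$, and $|k_4|+|k_5|\preceq\e\delta^5$. Choose a unit vector $\mathbf{c}\in\R^5$ solving the four equations
$$
k_1=k_2=k_3=k_4+k_5=0.
$$

The second term of \eqref{eqFz} contributes
$$
\gamma\int dq\int_{-\delta}^0\big((uv)(z+a,p,q)-(uv)(z,p,q)\big)\,dp.
$$
To the same order this equals $\frac23\gamma a\delta^3\int(u_{ppp}v_p-u_pv_{ppp})(z,0,q)\,dq$. Since $\delta^2\preceq a$, some $\gamma$ with $|\gamma|\preceq\e$ cancels what is left of \eqref{eqFive}.

The remainders have degree at least five. Each spatial derivative of a Gaussian kernel costs $R^{-1/2}$ times a polynomial in the rescaled variables. As $R\ge R_0$, shifts by $\delta$ in space and by $r$ in time affect the Gaussian integrals by factors $\preceq1$. After division by the denominator, the $q$-integral of the two Gaussians is a bridge density, which is $O(R^{-1/2})$. Hence
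$$
|\E_QF_z|\preceq\e\delta\,(\delta/\sqrt R)^5R^{-1/2}\preceq\e t^2R^{-3}.\qedhere
$$
\end{proof}

\subsection{Summation over scales}\label{secSummation}
\begin{proof}[Proof of Proposition~\ref{propLinear}]
Put $H_Q=\E_Q\sum_{z\in Q}F_z$. Up to a function of negligible integral, $H_Q$ is supported on $P_{3Q}$ and, by Lemma~\ref{lemMoments}, satisfies $|H_Q|\preceq\e t^{4/3}R^{-2}$.

For $R=R_0$ let $U_Q=\sum_{z\in Q}F_z-H_Q$. For $R>R_0$ let $U_Q=H_{Q_1}+H_{Q_2}-H_Q$, where $Q_1,Q_2$ are the halves of $Q$. Then $U_Q$ has the same support property and bound as $H_Q$, and $\E_QU_Q=0$. Since $\Psi^{3Q}$ does not depend on $X$ inside $3Q$, Lemma~\ref{lemCone} gives
$$
\Big|\int\Psi U_Q\,d\m_2\Big|=\Big|\int(\Psi-\Psi^{3Q})U_Q\,d\m_2\Big|\preceq\e t^{4/3}R^{3/2}.
$$
We have $\sum_zF_z=\sum_QU_Q+\sum_{|Q|=1}H_Q$, and there are $\preceq1/R$ intervals of length $R$. The sum over dyadic $R$ converges. This proves \eqref{eqBrownianGoal}.
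\end{proof}

\subsection{Improving the approximation}

\begin{thm}\label{thmStep}
There is an absolute constant $\beta\in(0,1/100)$ such that the following holds under Assumption~\ref{assModel}, for $\e$ small enough. There is $\vt$ with $|\vt|\le C\e$ such that
$$
|[f(M^{[0,1]}-L^1_\vt)g]|\le\e\,d^{4\beta}
$$
for all $f,g$ supported in a common interval of length $4W$.
\end{thm}
\begin{proof}
The vector $\mathbf{c}$ is unchanged by translations, so we may take the interval to be $[-2W,2W]$. Write $\Delta_i=[f(M_i^{[0,1]}-L^1)g]$ and $\Delta(\vt)=[f(L^1_\vt-L^1)g]$. For $c_2$ small, Propositions~\ref{propExpansion} and~\ref{propLinear} give
\begin{equation}\label{eqRelation}
\sum_{i=0}^4\mathbf{c}_i\Delta_i=O(\e\tau^{1/4}).
\end{equation}
Apply \eqref{eqExpansion} to $L_\vt$, and Lemma~\ref{lemParameters}(b) to each block. For $|\vt|\le C\e$ this yields
\begin{equation}\label{eqAdditive}
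\Delta(\vt)=\sum_{i=1}^4\frac{\vt_i}{\e}\Delta_i+O(\e\tau^{1/4}).
\end{equation}

For point data, replacing the two halves of $M^{[0,1]}$ in turn gives $|\Delta_0|\le3\e$. Take $\vt=\e(\mathbf{c}_1,\dots,\mathbf{c}_4)$ in \eqref{eqAdditive}. By \eqref{eqRelation} and Lemma~\ref{lemParameters}(c), we get $|(\mathbf{c}_1,\dots,\mathbf{c}_4)|\le C|\mathbf{c}_0|+C\tau^{1/4}$. Hence $|\mathbf{c}_0|\ge c$. Now take $\vt=-\e(\mathbf{c}_1,\dots,\mathbf{c}_4)/\mathbf{c}_0$. Then $\Delta_0-\Delta(\vt)=O(\e\tau^{1/4})$, and $\tau$ is a fixed power of $d$.
\end{proof}

\section{A finite-size criterion}\label{secCriterion}

\subsection{The models}
In the plane with coordinates $(x,t)$, consider either the lattice $\{(x,t)\in\Z^2:x+t\text{ even}\}$ or a Poisson process of intensity $1/2$. The points carry i.i.d.\ weights $\omega\ge0$ with law $\mu$. A path is a $1$-Lipschitz function on a time interval $[s,t]$. Its weight is the sum of the weights on its graph over $(s,t]$. Let $G(x,s;y,t)$ be the largest weight of a path from $(x,s)$ to $(y,t)$. This is the usual last passage time in the coordinates $x=i-k$, $t=i+k$.

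Fix a direction $v\in(-1,1)$. In the Poisson case we take $v=0$, which is no restriction by Lorentz invariance. For $\theta=(a,b,\sigma,\lambda)$ with $\sigma,\lambda>0$, define
\begin{equation}\label{eqScaling}
G_n^\theta(x,s;y,t)=\frac{G(vns+\lambda n^{2/3}x,ns;\,vnt+\lambda n^{2/3}y,nt)-an(t-s)-b\lambda n^{2/3}(y-x)}{\sigma n^{1/3}}.
\end{equation}
We call $\kappa=\sigma/\lambda^2$ the \emph{curvature}. The distance between two parameters at scale $n$ is
$$
\frac{n^{2/3}|a-a'|+n^{1/3}\lambda|b-b'|}{\sigma}+\Big|\log\frac{\sigma'}{\sigma}\Big|+\Big|\log\frac{\lambda'}{\lambda}\Big|.
$$
It increases with $n$. Comparing $G_n^\theta$ with $L_\vt$ is the same as comparing $G_n^{\theta'}$ with $L$, for a $\theta'$ at distance $\asymp|\vt|$ from $\theta$.

To control tails, choose any space-time origin and any $u\in\R$, and consider the sheared field
\begin{equation}\label{eqSheared}
G_n^\theta(x+us,s;y+ut,t)+2u(y-x)+u^2(t-s).
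\end{equation}
We transform paths and their weights accordingly. For $p=1,2$, let $Z_p$ be the larger of the following two quantities:
\begin{itemize}
\item the supremum of $\mathrm{weight}(\pi)+p\max|\pi|$, over paths $\pi$ on subintervals of $[0,1]$ that start in $[-1,1]$;
\item the supremum of minus \eqref{eqSheared}, over $|x|,|y|\le2$ and $s,t\in[0,1]$ with $t-s\ge1/4$.
\end{itemize}

Let $C_0\ge2$ be a large absolute constant, and let $n$ be a power of $2$ with $n\ge2$ and $\lambda n^{2/3}\ge2$. We say that $\Hy(n,\e)$ holds with parameter $\theta$ if:
\begin{itemize}
\item[(H1)] $|[f(G_n^\theta(\cdot,0;\cdot,1)-L^1)g]|\le\e$ for all $f,g$ supported in a common interval of length $W$;
\item[(H2)] $\E e^{Z_1}\le C_0$ for all origins and all $|u|\le W$.
\end{itemize}
The stronger condition $\Hy^+(n,\e)$ has $2W$ in place of $W$, and $\E e^{2Z_2}\le C_0$ in (H2).

A change of $\theta$ by $\eta\le\e^{1/2}$ changes the bound in (H1) by $\Lambda^C\eta$, by Lemma~\ref{lemParameters}(a). After such a change, (H2) still gives exponential tails, with $\frac12\max|\pi|$ in place of $\max|\pi|$. This is all that the next two lemmas use.

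\subsection{Tails and convergence}

\begin{lem}\label{lemTame}
If (H2) holds at scale $2^{-30}n$, then $G_n^\theta(\cdot,0;\cdot,1)$ is tame and local.
\end{lem}
\begin{proof}
By a union bound, w.o.p.\ the variables $Z_1$ at the smaller scale are at most $\Lambda^2+C\log(2+|x|)$, for origins $x$ and shears $u$ in a fine fixed grid. A shear $u$ at scale $n$ is a shear $2^{-10}u$ at the smaller scale. Cut an arbitrary path into $2^{30}$ pieces for the upper bound, and a straight segment for the lower bound. This gives \eqref{eqTame}.

The same estimate with $u=0$ bounds the weight of a path by $\ell$ minus its largest displacement. So for $|y-x|\le\ell^{5/4}$, optimal paths stay within $3\ell^{5/2}$ of $x$. Locality follows, since the weights in disjoint strips are independent.
\end{proof}

\begin{lem}\label{lemCompactness}
Consider a sequence of models, scales $N$, parameters $\theta$ and numbers $\e\to0$. Suppose that for every fixed $i\ge1$, eventually $\Hy(2^{-i}N,\e)$ holds, with a parameter within $\e^{1/2}$ of $\theta$ at that scale. Then, for any origins and any shears $|u|\le10W$, the fields \eqref{eqSheared} at scale $N$ converge in law to $\cL$, uniformly on compact subsets of $\{s<t\}$. Moreover $\limsup\E e^{2Z_2}\le C_*$, where $C_*$ is an absolute constant that does not depend on $C_0$.
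\end{lem}
\begin{proof}
For large $i$, the shear at scale $2^{-i}N$ is well inside the range covered by (H1) and (H2). Fix a compact set and a large $j$. By a union bound, the following has probability at least $1-Ce^{-cA}$: for all large $i\le j$, the variables $Z_1$ at scale $2^{-i}N$ are at most $\ell_i=A+Ci$, with logarithmic corrections for distant origins and shears.

On this event, iterate Lemma~\ref{lemRegular} with $\ell_i$ in place of $\ell$. For large $i$, the passage times from a point in the compact set satisfy \eqref{eqRegular} at scale $2^{-i}$, with constants $O(\ell_i)$, at the dyadic times of level $i$. Evolving for a further time between $2^{-i}$ and $2^{1-i}$ changes them by $O(\ell_i^22^{-i/3})$. The same argument applies to the starting point. So the fields are tight and have continuous limits.

The displacement term in $Z_1$ makes optimal paths tight. Hence every limit $\mathcal{M}$ obeys the metric composition law and has independent increments. By (H1), over short dyadic intervals $f\mathcal{M}$ has the law of the landscape evolution of $f$. This holds first for finitely supported $f$, and then in general by monotone limits. By composition and continuity, the passage times from a point have the same multi-time law as in $\cL$. Lemma~\ref{lemKnownDZ} identifies $\mathcal{M}$ with $\cL$.

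Next cut a path into $2^{30}$ time blocks, sum over the cells in which it enters them, and use independence and (H2). Together with the analogous bound along straight segments, this gives $\E e^{3Z_2}\le C(C_0)$. So $e^{2Z_2}$ is uniformly integrable. To bound $Z_2$ in the limit, split a path at its farthest point. Pieces of duration less than $2^{-i}$ contribute $O(\ell_i2^{-i/3})$, and longer pieces converge. Thus every limit of $Z_2$ is bounded by the corresponding functional of $\cL$ plus a constant. This functional has all exponential moments by Lemma~\ref{lemKnownShape}.
\end{proof}

We fix $C_0$ larger than $C_*+1$, for the constants $C_*$ of Lemmas~\ref{lemCompactness} and~\ref{lemKnownBase}.

\subsection{Iteration}

\begin{thm}\label{thmCriterion}
Fix a sufficiently small $c_0>0$. Let $\e$ be small enough depending on $c_0$, and put $d=\e^{c_0}$. Suppose that $\Hy(n,\e)$ holds with one parameter $\theta$ at all scales $n\in[d^2\bar n,\bar n]$. Then there is $\theta_\infty$, within $C\e$ of $\theta$ at scale $\bar n$, such that
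$$
\Hy^+\big(n,\ \e\,(nd/\bar n)^{-\beta}\big)
$$
holds with parameter $\theta_\infty$ for all $n>\bar n$.
\end{thm}
\begin{proof}
Put $\e_n=\e\min(1,(n/\bar n)^{-2\beta})$, and $\theta_n=\theta$ for $n\le\bar n$. We construct $\theta_N$ for $N>\bar n$ inductively, so that $\Hy(N,\e_N)$ holds and $\theta_N$ is within $C\e_N$ of $\theta_{N/2}$ at scale $N$.

Let $d_N\asymp\e_N^{c_0}$ be a power of $2$, and let $\e'=\e_Nd_N^{-3\beta}$. The scales $n\in[2^{-30}d_NN,N/2]$ are covered by the induction. At such a scale $\theta_{N/2}$ is within $C\e_n$ of $\theta_n$, because the errors form a geometric series, and $\e_n\le C\e_Nd_N^{-2\beta}$. By Lemma~\ref{lemTame}, the model at scale $N$ with parameter $\theta_{N/2}$ therefore satisfies Assumption~\ref{assModel} with $\e'$ and $d_N$. Theorem~\ref{thmStep} gives a $\theta_N$ for which (H1) holds with error $\e'd_N^{4\beta}\le\e_N$. Since $c_0$ is small, it holds even on intervals three times longer than required.

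For point data, replacing the two halves shows that (H1) at scale $N$ also holds with parameter $\theta_{N/2}$ and error $3\e_{N/2}$. By Lemma~\ref{lemParameters}(c), the two parameters are within $C\e_N$. Lemma~\ref{lemCompactness} gives (H2) at scale $N$ when $\e$ is small, since a sequence of counterexamples would contradict it. This closes the induction.

The $\theta_n$ converge to a $\theta_\infty$ that is within $C\e_n$ of $\theta_n$ at scale $n$. Passing to $\theta_\infty$ costs a factor $\log^C(1/\e_n)$ in (H1), which the stated bound absorbs. The stronger form of (H2) again follows from Lemma~\ref{lemCompactness}.
\end{proof}

\section{Scaling limit}\label{secLimit}

\subsection{The three regimes}
Let $\mu_*$ be the exponential law of mean $1$ in the lattice case, and the unit mass at $1$ in the Poisson case. Convergence to $\cL$ means convergence in law, uniformly on compact subsets of $\{s<t\}$. Let $\mathcal{D}_n$ be the largest horizontal distance between an optimal path from $(0,0)$ to $(vn,n)$ and the straight segment.

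\begin{thm}\label{thmMain}
There is $\eta>0$, depending only on $v$, such that the following holds.
\begin{itemize}
\item[(a)] If the $L^5$ Wasserstein distance between $\mu$ and $\mu_*$ is at most $\eta$, then $G_n^\theta\to\cL$ for some $\theta$.
\end{itemize}
Now let $\nu$ be a law on $[0,\infty)$ with $\nu(x,\infty)\sim Ax^{-\alpha}$, $A>0$. Let $\mu=(1-p)\mu_*+p\nu$, where $p>0$ is small enough depending on $\nu$ and $v$.
\begin{itemize}
\item[(b)] If $\alpha=5$, there are $a,b\in\R$ and $\kappa>0$ such that $G_n^{(a,b,\sigma_n,\lambda_n)}\to\cL$, where
\begin{equation}\label{eqLog}
\sigma_n=\Big(\frac{pA\log n}{8\sqrt\kappa}\Big)^{2/9},\qquad\lambda_n=\sqrt{\sigma_n/\kappa}.
\end{equation}
\item[(c)] If $5-\eta<\alpha<5$, there are sequences $s_n,w_n$ and a constant $c_\mu>0$ such that, writing $G_n=G(0,0;vn,n)$,
$$
\operatorname{Var}G_n\asymp s_n^2,\qquad\liminf_{n\to\infty}\Pb(G_n-\E G_n>xs_n)\ge c_\mu x^{-\alpha}\quad\text{for }x\ge1.
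$$
The variables $\mathcal{D}_n/w_n$ are tight, and $\Pb(\mathcal{D}_n\ge c_\mu w_n)\ge1/2$ for large $n$. In the Poisson case one can take
$$
s_n=n^{3/(2\alpha-1)},\qquad w_n=n^{(\alpha+1)/(2\alpha-1)}.
$$
In the lattice case, all limit points of $\log s_n/\log n$ and $\log w_n/\log n$ are within $C(5-\alpha)^{1+c}$ of these exponents, where $C,c>0$ are absolute constants.
\end{itemize}
\end{thm}

Part (b) shows that the fifth moment in (a) cannot be replaced by a weak fifth moment. The tail bound in (c) rules out Tracy-Widom limits along every subsequence.

\subsection{Raising the truncation}
Fix a small absolute constant $c_0$; how small is determined in Section~\ref{secFlow}. We define levels $h_0<h_1<\cdots$. \emph{Model $k$} is the model with weights $\omega\one\{\omega\le h_k\}$. Let $U>0$ be a function on $[h_0,\infty)$ such that
\begin{equation}\label{eqU}
x^5\,\Pb(\omega>x)\le U(x),\qquad\frac{U(x)}{U(y)}\le\max\Big(\frac xy,\frac yx\Big)^\beta.
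\end{equation}
Once the parameter $\theta_k=(a_k,b_k,\sigma_k,\lambda_k)$ of model $k$ is known, we put
\begin{equation}
n_k=(h_k/\sigma_k)^3,\quad\gamma_k=\lambda_k\sigma_k^{-5}U(h_k),\quad d_k=\gamma_k^{c_0},\quad h_{k+1}=h_kd_k^{-2}.
\end{equation}
At scale $n_k$, a weight $h_k$ has unit size. At scale $n$, the mean number per unit area of points with $\omega>h_k$ is at most
\begin{equation}\label{eqIntensity}
\gamma_k\,(n/n_k)^{5/3}.
\end{equation}
Consider the statement
\begin{equation}\label{eqInvariant}
\text{model $k$ satisfies }\Hy^+\big(n,\gamma_kd_k^{-20}(n/n_k)^{-\beta}\big)\text{ with }\theta_k\text{ for all }n\ge n_kd_k^{-4}.
\end{equation}

To start, choose a small $u_0>0$. By Lemma~\ref{lemKnownBase} and \eqref{eqAnti}, the solvable model satisfies the hypothesis of Theorem~\ref{thmCriterion} with $\e=u_0^2$ and some $\bar n$, with room to spare. The hypothesis involves finitely many scales and bounded regions of the plane. By \eqref{eqAnti} and dominated convergence, it remains true for model $0$ if first $h_0$ is large enough and then $\mu$ is close enough to $\mu_*$ in the weak topology.

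Let $\theta_0$ be the resulting limit parameter, which is close to the solvable one. We will always choose $U$ with $u_0\le U(h_0)\le2u_0$, so that $\gamma_0\asymp u_0$. For $h_0$ large, $n_0\ge\gamma_0^{-10}$, statement \eqref{eqInvariant} holds for $k=0$, and
\begin{equation}\label{eqStart}
\text{model $0$ satisfies }\Hy^+(n,\gamma_0)\text{ for all }n\ge\gamma_0n_0.
\end{equation}

\begin{prop}\label{propFlow}
There are absolute constants $\gamma_*,c>0$ such that the following holds as long as $\gamma_0,\dots,\gamma_k\le\gamma_*$. There is $\theta_{k+1}$, within $\gamma_kd_k^{-20}$ of $\theta_k$ at scale $n_kd_k^{-9}$, for which \eqref{eqInvariant} holds with $k+1$. Moreover, with $\kappa_k=\sigma_k/\lambda_k^2$,
\begin{equation}\label{eqFlow}
\begin{aligned}
\log\frac{\sigma_{k+1}}{\sigma_k}&=\frac{\lambda_k}{60\,\sigma_k^5}\,\E[\omega^5;h_k<\omega\le h_{k+1}]+O(\gamma_k^{1+c}),\\
\log\frac{\kappa_{k+1}}{\kappa_k}&=O(\gamma_k^{1+c}).
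\end{aligned}
\end{equation}
\end{prop}

\begin{proof}[Proof of the first assertion]
We argue by induction and write $\gamma,d$ for $\gamma_k,d_k$. Call a point \emph{new} if $h_k<\omega\le h_{k+1}$. Let $\bar n\asymp n_kd^{-9}$ be a power of $2$, and let $n\in[d^2\bar n,\bar n]$. At scale $n$ the new weights are smaller than $1$, and by \eqref{eqIntensity} their density is at most $C\gamma d^{-15}$.

Let $\mathcal{N}(r)$ be the number of new points in the sheared box $[-r,r]\times[0,1]$. The variable $Z_1$ of model $k+1$ is at most the variable $Z_2$ of model $k$ plus $Y=\sup_{r\ge0}(\mathcal{N}(r)-r)$. Since the density is small, $\E e^{2Y}\le2$. By Cauchy-Schwarz, (H2) holds for model $k+1$.

In both models, the paths relevant for (H1) w.o.p.\ lie in a box of width $\Lambda^C$. This box contains no new point with probability at least $1-\gamma d^{-16}$. So model $k+1$ satisfies $\Hy(n,\e)$ with parameter $\theta_k$ and $\e=C\gamma d^{-20+7\beta}$. Theorem~\ref{thmCriterion} provides $\theta_{k+1}$. Then $n_{k+1}\asymp n_kd^{-6}$, and the error at a scale $n>\bar n$ is at most
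$$
C\gamma d^{-20+3\beta}(n/n_{k+1})^{-\beta}.
$$
By \eqref{eqU}, $\frac12d^{2\beta}\le\gamma_{k+1}/\gamma\le2d^{-2\beta}$. This gives \eqref{eqInvariant} for $k+1$.
\end{proof}

\subsection{The effect of the new weights}\label{secFlow}
We now prove \eqref{eqFlow}. We evaluate both models on random data for which everything can be computed. Here $\Lambda,\ell,W$ and the negligible errors refer to $\e=\gamma^{3/4}$.

Let $N\asymp n_kd^{-C_2}$ be a power of $2$, where $C_2=7+22/\beta$. Let $M,M'$ be the kernels of models $k$ and $k+1$ at scale $N$, both normalized with $\theta_k$. By \eqref{eqInvariant}, in the sense of (H1) they are within $\gamma d$ of $L^1$ and of
$$
L'(x,y)=\sigma'L^1(x/\lambda',y/\lambda')+a'+b'(y-x),
$$
respectively. Here $\sigma'=\sigma_{k+1}/\sigma_k$ and $\lambda'=\lambda_{k+1}/\lambda_k$, and we put $\kappa'=\sigma'/\lambda'^2$.

Let $\rho(dw)$ be the intensity per unit area of new points with rescaled weight $w$. It has mass at most $\gamma d^{-2C_2}$ and is supported on $w\le d$. Put $\rho_j=\int w^j\rho(dw)$. Since the points have density $1/2$,
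\begin{equation}\label{eqFifth}
\rho_5=\tfrac12\lambda_k\sigma_k^{-5}\,\E[\omega^5;h_k<\omega\le h_{k+1}]\lesssim\gamma d^{-2\beta}.
\end{equation}
By Lemma~\ref{lemParameters}(c), the numbers $a',b',\sigma'-1,\lambda'-1$ are $\lesssim\gamma d^{-2C_2}$ in size. By taking $c_0$ small, we can make $d^{-C_2}$ an arbitrarily small power of $1/\gamma$.

\subsubsection{The test data}
Let $J=[-\ell^6,\ell^6]$. Let $f$ have Brownian increments of variance $2$, and let $g$ have independent Brownian increments of variance $2\sigma'^2/\lambda'$. Thus $f$ is stationary for $L$, while $g$ is stationary for $L'$. Let $V$ be the sum of the two variances.

Give $f(0)+g(0)$ Lebesgue measure, and multiply by the weight
$$
\psi\big((f+g)(-\ell^6)\big)\,\psi\big((f+g)(\ell^6)\big).
$$
Here $\psi$ is the Gaussian density with variance $\ell^2$ and mean $-y$, where $y\in[\ell^3,2\ell^3]$. This defines a measure $\mathbb{Q}$ of mass at most $1$. For a kernel $A$ put
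$$
R(A)=\int\Pb(f_JAg_J>0)\,d\mathbb{Q}.
$$
Near the ends of $J$, $f+g$ is w.o.p.\ of order $-\ell^3$. So it does not matter at which time the restriction to $J$ is imposed, or whether $J$ is shortened by $O(\ell)$.

Let $\phi$ be the centered Gaussian density with variance $2\ell^2+2V\ell^6$. Using the Fourier transform, define $F_\sigma=\exp(-\frac23\sigma^3\partial^3)\phi$.

\begin{lem}\label{lemTest}
Up to negligible errors, $R(L^1)=F_1(2y)$ and $R(L')=F_{\sigma'}\big(2y-2a'-b'^2/(2\kappa')\big)$.
\end{lem}
\begin{proof}
Let $J_0$ be $J$ shortened by $\ell$ at both ends. By Lemma~\ref{lemKnownReversal}, before weighting $f_1=fL^1$ has law $\m$. Moreover, w.o.p.\ $f(\pm\ell^6)$ is determined by $f_1$ within distance $\ell$ and by an independent local kernel. So the differences $f_1(\pm(\ell^6-\ell))-f(\pm\ell^6)$ are independent of each other and of $f_1$ on $J_0$, up to negligible errors. By Lemma~\ref{lemKnownBR}, their characteristic function is $\exp(-\ell k^2-ik^3/3)$ for $|k|\le1$. Larger $|k|$ do not matter, because the Fourier transform of $\psi$ is negligible there.

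Thus on $J_0$ the sum $f_1+g$ is a Brownian motion of variance $V$, weighted at each end by $\psi$ convolved with the law of this difference and of the increment of $g$. By the reflection principle, the transition density from $-y_1$ to $-y_2$ on the event of exceeding $0$ is the heat kernel evaluated at $y_1+y_2$. Convolving all these densities gives $F_1(2y)$.

For $L'$ we act on $g$ instead. By scaling, the cubic term acquires the factor $\sigma'^3$. The constant $a'$ shifts both ends. By shear invariance, the tilt $b'$ amounts to a further shift $b'^2/(4\kappa')$ and a small translation. The translation changes the variances at the two ends by opposite amounts, so it has no effect.
\end{proof}

\subsubsection{Adding one point}

\begin{lem}\label{lemSprinkle}
We have
$$
\Big|R(M')-R(M)+\frac{\rho_3}{3}F_1'(2y)+\frac{\rho_5}{15}F_1'''(2y)\Big|\lesssim\gamma d.
$$
The same holds if both kernels are sheared as in \eqref{eqSheared}, with $u=\pm1$.
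\end{lem}
\begin{proof}
The relevant paths w.o.p.\ lie in a box of width $\Lambda^C$. The probability that it contains two new points is $\lesssim\gamma^2d^{-4C_2}$. Let $S_s(x)$ be the sum of the forward profile from $f$ and the backward profile from $g$ at $(x,s)$, in model $k$. A single new point at $(x,s)$ with weight $w$ changes the value from $\sup S_s$ to $\max(\sup S_s,S_s(x)+w)$. To first order, therefore,
\begin{equation}\label{eqMecke}
R(M')-R(M)=\int\rho(dw)\int_0^1ds\int dx\ \mathbb{Q}\big(\sup S_s\le0<S_s(x)+w\big).
\end{equation}
On the lattice the integral is a sum over sites, and the old weight at $(x,s)$ is zero. Since $\rho$ has mass at most $\gamma d^{-2C_2}$, it suffices to evaluate the integrand within $\gamma^c$, for some $c>0$ independent of $c_0$.

This requires a model that is under control well below the scale $n_k$. Let $c_3$ be a small absolute constant, with $c_0\ll c_3$. Take the largest $j\le k$ with $n_j\le\gamma^{2c_3}n_k$, or $j=0$ if there is none. By \eqref{eqU} and \eqref{eqIntensity}, models $j$ and $k$ agree in the box with probability at least $1-\gamma^{0.9}$. Hence $\theta_j$ is within $\gamma^{0.8}$ of $\theta_k$ and $\theta_{k+1}$ at scale $N$. By \eqref{eqInvariant} or \eqref{eqStart}, model $j$ satisfies Assumption~\ref{assModel} with $\e=\gamma^{3/4}$, down to a duration $e\asymp\gamma^{c_3}$. It does so for either of the two landscapes, and with $a',b'$ omitted.

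We use model $j$ in \eqref{eqMecke}. By (R1), its profiles at times in $e\Z$ are $e$-regular. By Lemma~\ref{lemRegular} and (H2), rounding $s$ to $e\Z$, moving $x$ within a cell, or removing one weight changes $S_s(x)$ and $\sup S_s$ by at most $\ell^3e^{1/3}$, w.o.p. Under $\mathbb{Q}$ both quantities have bounded densities, so the integrand changes by $\lesssim e^{1/3}$. The rescaled lattice mesh is smaller than $\gamma$, so the lattice sum may be replaced by the integral.

For $s\in e\Z$, the integrand is a difference of two probabilities that a max-plus product is nonpositive, one with and one without $w$ added at the junction point $(x,s)$. Replace the blocks before time $s$ by $L$, starting from time $0$. Then replace the blocks after time $s$ by $L'$ without $a',b'$, starting from time $1$. In each step one of the two adjacent profiles is Brownian, so Proposition~\ref{propBlock} applies. The total error is at most $\gamma^{3/4}e^{-C}$. A shear does not affect this argument, and the landscape is shear invariant.

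After these replacements, $S_s$ is a weighted Brownian motion as in Lemma~\ref{lemTest}, with $\sigma^3=s+(1-s)\sigma'^3$. Take the Laplace transform in the length of the interval, with variable $Vk^2/2$. The free kernel at distance $y$ becomes $e^{-ky}/(Vk)$. The kernel killed at $0$, between $-y_1$ and $-z$ with $z<y_1$, becomes $2e^{-ky_1}\sinh(kz)/(Vk)$. Moreover
$$
\int_0^w\frac{4e^{-k(y_1+y_2)}\sinh^2(kz)}{V^2k^2}\,dz=\frac{e^{-k(y_1+y_2)}}{Vk}\cdot\frac2V\int_0^w(w-z)(e^{2kz}-e^{-2kz})\,dz.
$$
So the $x$-integral in \eqref{eqMecke} equals
\begin{multline*}
\frac2V\int_0^w(w-z)\big(F_\sigma(2y-2z)-F_\sigma(2y+2z)\big)\,dz\\
=-\frac4V\Big(\frac{w^3}3F_\sigma'(2y)+\frac{w^5}{15}F_\sigma'''(2y)\Big)+O(w^7).
\end{multline*}
Finally $V-4$ and $\sigma-1$ are $\lesssim\gamma d^{-2C_2}$ in size, and $\rho_7\le d^2\rho_5\lesssim\gamma d$.
\end{proof}

\begin{proof}[Proof of \eqref{eqFlow}]
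Shearing by $u$ leaves the law of $L^1$ unchanged. In $L'$ it replaces $a'$ by $a'_u=a'+b'u-(\kappa'-1)u^2$, and it leaves the tilt $\lesssim\gamma d^{-2C_2}$ in size. Expand the formula of Lemma~\ref{lemTest} to first order and compare with Lemma~\ref{lemSprinkle}. For $u=0,\pm1$ we get
$$
\Big|\Big(2a'_u-\frac{\rho_3}3\Big)F_1'(2y)+\Big(\frac23(\sigma'^3-1)-\frac{\rho_5}{15}\Big)F_1'''(2y)\Big|\lesssim\gamma d.
$$
After rescaling by $\ell^3$, $F_1$ converges with its derivatives to a Gaussian density. So $F_1'(2y)$ and $F_1'''(2y)$ are linearly independent on $y\in[\ell^3,2\ell^3]$, with constants that are powers of $\ell$. Both coefficients are therefore $\lesssim\gamma d$ in size. The three values of $u$ give $|\kappa'-1|\lesssim\gamma d$. The second coefficient gives $|\sigma'^3-1-\rho_5/10|\lesssim\gamma d$. Together with \eqref{eqFifth}, this is \eqref{eqFlow}.
\end{proof}

\subsection{Asymptotics}
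\begin{proof}[Proof of Theorem~\ref{thmMain}]
We first solve the recursion \eqref{eqFlow} and then remove the truncation. Note that $\gamma_k=\kappa_k^{-1/2}\sigma_k^{-9/2}U(h_k)$.

\medskip\noindent\textbf{Finite fifth moment.} For $h_0$ large and then $\eta$ small, $\E[\omega^5;\omega>h_0]\le u_0$. Take
$$
U(x)=u_0(x/h_0)^{-\beta}+\sup_{y\ge h_0}y^5\,\Pb(\omega>y)\max(x/y,y/x)^{-\beta}.
$$
Then $\int U(x)\,dx/x\le Cu_0$, and hence $\sum_kU(h_k)\le Cu_0$. For $u_0$ small, induction with \eqref{eqFlow} shows that $\sigma_k,\kappa_k$ stay within a factor $2$ of their initial values and that $\gamma_k\le\gamma_*$. The increments in \eqref{eqFlow} are summable. So $\sigma_k$ and $\kappa_k$ have positive limits, and $\gamma_k\to0$.

\medskip\noindent\textbf{Power tails.} For $h_0$ large and then $p$ small, we may take
$$
U(x)=2pAx^{5-\alpha}+u_0(x/h_0)^{-\beta}.
$$
Write $\gamma_k=x_k+y_k$ accordingly, and put $l_k=\log(h_{k+1}/h_k)=2c_0\log(1/\gamma_k)\ge1$. Let $\Delta_k$ be the main term in \eqref{eqFlow}. Then
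\begin{equation}\label{eqRecursion}
\log\frac{x_{k+1}}{x_k}=(5-\alpha)l_k-\frac92\Delta_k+O(\gamma_k^{1+c}),\qquad
cx_kl_k\le\Delta_k\le C\gamma_kl_ke^{(5-\alpha)l_k}.
\end{equation}
Similarly $\log(y_{k+1}/y_k)\le-\beta l_k/2$, after decreasing $\gamma_*$ if necessary.

If $x_k\ge C\max(5-\alpha,y_k)$, then $x_{k+1}\le x_k$. Otherwise $\gamma_k\le C\max(5-\alpha,\gamma_0)$ and $\gamma_{k+1}\le\gamma_k^{1/2}$. Hence $\sup_k\gamma_k$ is as small as we wish when $u_0$ and $\eta$ are small, and Proposition~\ref{propFlow} applies for all $k$. Also $y_k/x_k\to0$.

Let $\alpha=5$. For large $k$, \eqref{eqRecursion} gives $1/x_{k+1}-1/x_k\asymp l_k$. So $\gamma_k\asymp1/\log h_k\le C/k$ and $\sum\gamma_k^{1+c}<\infty$. Thus $\kappa_k\to\kappa>0$. Since $\E[\omega^5;h_k<\omega\le h_{k+1}]\sim5pAl_k$, we find
\begin{equation}\label{eqSigmaLog}
\sigma_{k+1}^{9/2}-\sigma_k^{9/2}\sim\frac{3}{40\sqrt\kappa}\,5pAl_k,\qquad\text{hence}\qquad\sigma_k^{9/2}\sim\frac{3pA}{8\sqrt\kappa}\log h_k.
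\end{equation}

Let $\alpha<5$. For large $k$, \eqref{eqRecursion} shows that $\log x_k$ increases by at least $c(5-\alpha)$ when $x_k\le c(5-\alpha)$, and decreases by at least that amount when $x_k\ge C(5-\alpha)$. One step can overshoot the interval between these thresholds by at most a bounded factor. So for all large $k$,
\begin{equation}\label{eqFixedPoint}
c(5-\alpha)\le\gamma_k\le C(5-\alpha).
\end{equation}

In all cases, the distance bounds in Proposition~\ref{propFlow} sum geometrically. Thus $a_k,b_k$ converge to limits $a,b$. At scales up to $n_kd_k^{-12}$, replacing $(a_k,b_k)$ by $(a,b)$ moves $\theta_k$ by at most $\gamma_k^{1/2}$.

\medskip\noindent\textbf{Removing the truncation.} Given a large $n$, choose $k$ with $n_kd_k^{-5}\le n\le n_kd_k^{-12}$. Work at scale $n$ with parameter $\theta_k$. By \eqref{eqU} and \eqref{eqIntensity}, the points with $\omega>h_k$ have density at most $\gamma_k^{1/2}$. The same bound holds for the mean, per unit area, of the sum of the first three powers of their rescaled weights.

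Let $\Xi(r)$ be their total weight in $[-r,r]\times[0,1]$. A path $\pi$ starting in $[-1,1]$ has weight at most
\begin{equation}\label{eqFullBound}
Z_2-2\max|\pi|+\Xi(\max|\pi|),
\end{equation}
where $Z_2$ refers to model $k$. By the maximal ergodic inequality, $\Xi(r)\le r/2$ for all $r\ge1$ with probability at least $1-C\gamma_k^{1/2}$. So, with probability close to one, the optimal paths of both models lie in a bounded box that contains no omitted point. The two models then agree. The same argument applies to any compact set of endpoints, and passing from powers of $2$ to general $n$ is a bounded rescaling.

In cases (a) and (b) we have $\gamma_k\to0$. By \eqref{eqInvariant} and Lemma~\ref{lemCompactness}, $G_n^{\theta_k}\to\cL$. This proves (a). In case (b), $\log h_k\sim\frac13\log n$, so \eqref{eqSigmaLog} gives \eqref{eqLog}.

\medskip\noindent\textbf{The exponents.} In case (c), put $s_n=\sigma_kn^{1/3}$ and $w_n=\lambda_kn^{2/3}$. The constants in $\asymp$ may now depend on $\mu$. The supremum of a random walk with negative drift and bounded third moments has a bounded second moment. We apply this to $\Xi(r)-r$ in \eqref{eqFullBound}, and use the lower bound $-Z_2$. It follows that $(G_n-an)/s_n$ is bounded in $L^2$ and that $\mathcal{D}_n/w_n$ is tight.

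By Lemma~\ref{lemCompactness}, the law of the rescaled model is as close as we wish to that of $\cL$ when $\eta$ is small. In $\cL$ the passage time is not constant, and the midpoint of the geodesic is almost surely unique and nonzero. This gives the lower bounds on the variance and on $\mathcal{D}_n$.

By \eqref{eqFixedPoint}, $n\asymp n_k$ and $s_n\asymp h_k$. The definitions of $\gamma_k$ and $\kappa_k$ then read
\begin{equation}\label{eqBalance}
nw_ns_n^{-\alpha}\asymp1,\qquad ns_n/w_n^2=\kappa_k.
\end{equation}
By the first relation, the box $[-1,1]\times[\frac13,\frac23]$ contains exactly one omitted point, of rescaled weight at least $x+C$, with probability at least a constant times $x^{-\alpha}$. Given this, the truncated passage times to and from that point are bounded below by a constant with probability at least $1/2$. This proves the tail bound.

Solving \eqref{eqBalance} gives
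$$
s_n\asymp(n^3/\kappa_k)^{1/(2\alpha-1)},\qquad w_n\asymp s_n^\alpha/n.
$$
On the lattice, \eqref{eqFlow} and \eqref{eqFixedPoint} yield $|\log\kappa_k|\le C(5-\alpha)^{1+c}\log n+O(1)$, which is the claim.

In the Poisson case, $G(0,0;x,t)$ has the law of $G(0,0;0,\sqrt{t^2-x^2})$, in each truncated model. For fixed $k$, model $k$ converges to $\cL$ with parameter $\theta_k$. Comparing $x=0$ with $x=\pm t^{2/3}$ as $t\to\infty$ forces $b_k=0$ and $\kappa_k=a_k/2$. The time constants $a_k$ increase to $a<\infty$. Hence $\kappa_k\asymp1$, and the exponents are exactly those in \eqref{eqFlory}.
\end{proof}

\section{TASEP with a moving wall}\label{secWall}
Consider TASEP with the step initial condition and i.i.d.\ waiting times $\omega_{i,k}$ of law $\mu$. A nondecreasing wall blocks the first particle. Let $T(i,0)$ be the time at which the wall reaches site $i$, and let $T(i,k)$ be the time of the $i$-th jump of particle $k$. Then
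\begin{equation}\label{eqTASEP}
T(i,k)=\max\{T(i-1,k),T(i,k-1)\}+\omega_{i,k},\qquad T(0,k)=0.
\end{equation}
For exponential waiting times this is the process of~\cite{BBF21}.

\begin{cor}
Let $\mu$ and $\theta=(a,b,\sigma,\lambda)$ be as in Theorem~\ref{thmMain}(a), on the lattice. Let $i_n\asymp n$, $j_n=i_n+\frac{1+v}2n+O(1)$ and $k_n=\frac{1-v}2n+O(1)$. Suppose that for $1\le i\le j_n$,
$$
T(i,0)=T_n+\big(a+(1-v)b\big)(i-i_n)-\sigma n^{1/3}\varphi_n\Big(\frac{(1-v)(i-i_n)}{\lambda n^{2/3}}\Big),
$$
where the $\varphi_n$ are uniformly bounded below and converge locally uniformly to a continuous function $\varphi$. Then
$$
\lim_{n\to\infty}\Pb\big(T(j_n,k_n)\le T_n+an+S\sigma n^{1/3}\big)
$$
exists and equals \eqref{eqBarrier} with $g(x)=x^2+\varphi(x)$.
\end{cor}
\begin{proof}
By \eqref{eqTASEP}, $T(j_n,k_n)$ is the maximum over $i$ of $T(i,0)$ plus the passage time from $(i,1)$ to $(j_n,k_n)$. Put the origin at $(i_n,1)$. The linear terms cancel, and the rescaled time is
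$$
\max_i\big\{G_n^\theta(x_i,s_i;o(1),1+o(1))-\varphi_n(x_i)\big\}+o(1).
$$
Here $x_i$ is the argument of $\varphi_n$ above, and $s_i=O(n^{-1/3}(1+|x_i|))$. Apply \eqref{eqFullBound} backwards from the endpoint, at a scale comparable to $n$. It shows that the maximizing $x_i$ is tight. By Theorem~\ref{thmMain}(a), the maximum converges in law to $\sup_x\{\cL(x,0;0,1)-\varphi(x)\}$, which has no atoms by \eqref{eqAnti} and localization. Finally $\cL(x,0;0,1)+x^2$ is an Airy$_2$ process.
\end{proof}

A wall of constant speed $1/(a+(1-v)b)$ corresponds to $\varphi=0$. It gives the GOE Tracy-Widom law $\mathrm{F}_1(2^{2/3}S)$, by~\cite{Jo03}. The barriers allowed here are more restricted than in~\cite{BBF21}; what is new is the class of waiting times.

\appendix
\section{Known results and estimates}\label{secKnown}
The directed landscape~\cite{DOV22} is continuous, has independent increments in time, and satisfies the metric composition law. Its law is invariant under translations, reflections in space and time, the $1{:}2{:}3$ scaling, and the shear \eqref{eqSheared}. The process $fL^t$ is the KPZ fixed point started from $f$~\cite{NQR20}.

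\begin{lem}[{\cite[Proposition 10.5 and Corollary 10.7]{DOV22}}]\label{lemKnownShape}
There is a random $\mathsf{C}$ with $\E\exp(c\,\mathsf{C}^{3/2})<\infty$ such that, for all $\mathbf{u}=(x,s;y,t)$,
$$
\Big|\cL(\mathbf{u})+\frac{(y-x)^2}{t-s}\Big|\le\mathsf{C}(t-s)^{1/3}\log^{4/3}\Big(\frac{2\|\mathbf{u}\|+4}{t-s}\Big)\log^{2/3}(\|\mathbf{u}\|+2).
$$
For $w\ge2$, the function $L^1(x,y)+(y-x)^2$ has modulus of continuity $\mathsf{C}_w\sqrt{r\log(4w/r)}$ on $[-w,w]^2$, where $\Pb(\mathsf{C}_w>x)\le w^Ce^{-cx^{3/2}}$.
\end{lem}

The next statement is the path integral formula of~\cite[Section 4.1 and Proposition 4.3]{MQR21}, written as a Fredholm series.

\begin{lem}\label{lemKnownMQR}
Let $f,g$ have finite supports in $[-w,w]$. Consider the transition density of Brownian motion $B$ from time $-2w$ to time $2w$. Let $H^f$ be its restriction to the event that $B\le f$ somewhere, and $H_g$ its restriction to the event that $B+g>0$ somewhere. With $x=-4w$, put
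$$
\mathsf{S}(z)=t^{-1/3}e^{2x^3/(3t^2)-zx/t}\operatorname{Ai}(-t^{-1/3}z+t^{-4/3}x^2)
$$
and $K(v,u)=\iint\mathsf{S}(z-v)H^f(z,z')\mathsf{S}(z'-u)\,dz\,dz'$. Then
\begin{equation}\label{eqSeries}
[fL^tg]=\sum_{j\ge0}\frac{(-1)^j}{j!}\int\det[K(v_i,u_k)]_{i,k\le j}\prod_{i\le j}H_g(u_i,v_i)\,du_i\,dv_i.
\end{equation}
\end{lem}

\begin{lem}\label{lemKnownReversal}
Put $(h\ominus A)(x)=\inf_y\{h(y)-A(x,y)\}$. If $f$ and $h$ have law $\m$ and are independent of $L^t$, then $(f,fL^t)$ and $(h\ominus L^t,h)$ have the same law. In particular $\m$ is invariant.
\end{lem}
This is skew time reversibility. The height function of stationary TASEP, run backwards in time and multiplied by $-1$, is again such a height function, modulo an additive constant. The identity passes to the scaling limit~\cite{MQR21}, and we give the constant Lebesgue measure. By the Markov property it extends to several times.

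\begin{lem}\label{lemKnownSH}
Let $\ell\le w\le1/\e$ and $t\in[\frac12,2]$. One can couple $L^t$ with Brownian motions $F_\pm$ of drifts $\pm Cw$ so that w.o.p., for all $x$ and $y<y'$ in $[-w,w]$,
$$
F_-(y')-F_-(y)\le L^t(x,y')-L^t(x,y)\le F_+(y')-F_+(y).
$$
For each $z$ there is an exponential variable $Q_z$ of rate $Cw$ such that $Q_z$, the increments of $F_+$ to the left of $z$, and the increments of $F_-$ to the right of $z$ are independent. For $r\le1$, w.o.p.\ $F_+-F_-$ is constant on $[z,z+r]$ if $Q_z>w^2\sqrt r$.
\end{lem}
Indeed, let $B_\pm$ be independent Brownian motions with these drifts. The pair $\big(B_-,\ B_-+\sup_{y\le\,\cdot}(B_+-B_-)(y)\big)$ is a marginal of the stationary horizon. The joint law of its increments is invariant under $L^t$~\cite[Theorem 2.1]{BSS24}. Let $F_\pm$ be its image. By Lemma~\ref{lemKnownShape}, the maximizers defining $F_-$ and $F_+$ on $[-w,w]$ lie w.o.p.\ to the left and to the right of this interval. The comparison then follows by path crossing. In the same representation for the image, put $Q_z=\sup_{y\le z}(B_+-B_-)(y)-(B_+-B_-)(z)$. The independence is the Burke theorem for the Brownian queue~\cite{OY01}. Two-sided comparisons of this kind were used in~\cite{BBS20}.

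\begin{lem}\label{lemKnownBR}
Let $B$ be a Brownian motion with $B(0)=0$, and let $0<t\le1$. Uniformly for $q$ in compact subsets of $\mathbb{C}$, as $r\to\infty$,
$$
e^{-q^2r}\,\E\exp\big(q\,BL^t(r)\big)=e^{q^3t/3}+O(e^{-cr^2}).
$$
\end{lem}
To see this, note that outside an event of probability $Ce^{-cr^2}$, the variable $BL^t(r)-B(r)$ depends only on the increments of $B$ within distance $r$ of the point $r$. By translation invariance and the exponential martingale, the left side converges at the stated rate to an entire function. For $q>0$, Girsanov's theorem identifies the limit with $\E\exp(q\,\tilde BL^t(0))$, where $\tilde B$ has drift $2q$ on the negative half-line and none on the positive one. This equals $e^{q^3t/3}$, by taking the scaling limit of the identity
\begin{equation}\label{eqRains}
\E\exp\big((w-z)G^{w,z}(i,k)\big)=\Big(\frac wz\Big)^i\Big(\frac{1-z}{1-w}\Big)^k
\end{equation}
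of Rains~\cite{Ra00} and Emrah-Janjigian-Sepp\"al\"ainen~\cite{EJS20}. Here $G^{w,z}$ is the exponential last passage time with boundary rates $w$ and $1-z$.

\begin{lem}[{\cite[Theorem 1.1]{DZ24}}]\label{lemKnownDZ}
Let $\mathcal{M}$ be a random continuous function on $\{(x,s;y,t):s<t\}$ that satisfies the reverse triangle inequality and has independent increments in time. Suppose that, from each starting point, its multi-time distributions are those of $\cL$. Then $\mathcal{M}$ is a directed landscape.
\end{lem}

\begin{lem}\label{lemKnownBase}
For $\mu=\mu_*$ there is $\theta$ with $G_n^\theta\to\cL$. Moreover $\limsup_n\E e^{2Z_2}\le C_*$, uniformly over origins and over shears in any bounded set, where $C_*$ is an absolute constant. Consequently the landscape is local.
\end{lem}
The convergence is the main theorem for classical models in~\cite{DV21}. That theorem also bounds all exponential moments of the negative part of $G_n^\theta$, uniformly on compact sets. For the upper tail on the lattice we use \eqref{eqRains} and $G\le G^{w,z}$. For a Poisson rectangle containing $N$ points on average, we use $\E e^{yG}\le\exp(4\sqrt N\sinh(y/2))$ for $y>0$, which follows from~\cite{Se98} and superadditivity. After rescaling, both bounds give
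$$
\limsup_{n\to\infty}\,\sup_y\E\exp\big(r(G_n^\theta(0,0;y,t)+2uy-u^2t)\big)\le e^{r^3t/12}
$$
for all fixed $r,t>0$ and $u\in\R$.

By superadditivity, the passage time between points of two unit squares is at most the passage time between two fixed points, one unit of time earlier and later, plus two variables controlled by the lower tail. Split a path at its farthest point, apply H\"older's inequality, and sum over squares with $u$ replaced by $u\pm5$. This bounds $\E e^{2Z_2}$. Lemma~\ref{lemTame} then shows that the solvable model is local for large $n$, and covariance bounds pass to the weak limit.

\end{document}
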